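\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\def\FF{{\mathbb F}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}
\def\Ccal{{\mathcal C}}
\def\Zcal{{\mathcal Z}}
\def\Fs{{\mathscr F}}
\def\Gs{{\mathscr G}}
\def\pt{{\scriptscriptstyle\bullet}}
\newcommand\per{\mathscr{D}}
\newcommand\Per{\mathscr{P}}
\newcommand\teich{\mathscr{T}}
\newcommand\HK{\mathrm{HK}}
\newcommand\Ho{\mathrm{Ho}}
\newcommand\BSpin{B\mathrm{Spin}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\Map{\operatorname{Map}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Coker{\operatorname{Coker}}
\newcommand\Orth{\operatorname{O}}
\newcommand\Arf{\operatorname{Arf}}
\newcommand\rk{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
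\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[A Torelli theorem for the full Teichm\"uller space]{A Torelli theorem for the full Teichm\"uller space of a hyperk\"ahler manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Torelli theorem for hyperk\"ahler manifolds describes one component of the Teichm\"uller space at a time, and there can be infinitely many. In complex dimension at least $4$ we supplement the periods by an invariant from real homotopy theory and obtain a finite map on the whole Teichm\"uller space. Exotic spheres show that `finite' cannot be replaced by `injective'. We also prove that the mapping class group is residually finite and virtually splits over an arithmetic group. This settles a problem and a question of Looijenga in these dimensions.
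\end{abstract}

\maketitle

\section*{Introduction}
Let $M$ be the $4m$-manifold underlying a compact irreducible hyperk\"ahler manifold. Verbitsky's Torelli theorem \cite{verbitsky}, in the form proved by Looijenga (\cite{looijenga}, Thm.\ 3.1), makes two assertions. Each connected component of the separated Teichm\"uller space $\teich_s$ is identified by the period map with the period domain $\per$, and the stabilizer of a component in the mapping class group acts on $H^2(M;\ZZ)$ with finite kernel. The theorem does not say in which component a complex structure lies, and Kreck and Su \cite{kreck-su} showed that there can be infinitely many to choose from. Its extensions to singular varieties by Menet \cite{menet} and Bakker--Lehn \cite{bl} also concern a single component. Looijenga posed the problem of finding a deformation invariant of Einstein metrics that tells the components apart up to finite ambiguity (\cite{looijenga}, Problem 3.4).

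We construct such an invariant for all $m\ge 2$, with no assumption on the deformation type or the Betti numbers. The $dd^c$-lemma does more than show that a K\"ahler manifold is formal: it singles out an equivalence between the de Rham algebra and the cohomology algebra, and this equivalence can be made to respect Pontryagin forms. The set $\Fs$ of all such equivalences depends only on $M$ and is diffeomorphic to a Euclidean space. So we get a map $\Phi:\teich_s\to\Fs$. It turns out that $\Phi$ can also be computed from the Einstein metric alone, and this forces it to be locally constant. Our main result, Theorem \ref{thm:main}, is that
\[
(\Per_s,\Phi):\teich_s\to\per\times\Fs
\]
is a finite covering of $\per\times\Lambda$, where $\Lambda\subset\Fs$ is a finite union of orbits of a cocompact lattice. The number of sheets is bounded.

One would like this map to be injective. We show that it need not be (Proposition \ref{prop:exotic}): for infinitely many Hilbert schemes of a $K3$ surface, there are distinct components which no invariant of topological isotopy classes can distinguish.

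We also sharpen the second assertion of the Torelli theorem. The mapping class group of $M$ is residually finite (Theorem \ref{thm:rf}), and so the stabilizer of a component has a subgroup of finite index that acts \emph{faithfully} on $H^2(M;\ZZ)$ (Corollary \ref{cor:split}). This answers Question 4.8 of \cite{looijenga}. For $m=1$ we have nothing to add to what is known.

\medskip
The invariant combines the formality argument of Deligne, Griffiths, Morgan and Sullivan \cite{dgms} with Sullivan's description of mapping class groups \cite{sullivan}, whose relevance to K\"ahler geometry was stressed by Hain \cite{hain}. The simultaneous use of the operators $d^c$ of a hyperk\"ahler metric goes back to Verbitsky and is the basis of the transgression formula of Gerasimov--Kotov \cite{gk}. A recent related result is Contr\`o's theorem that compact hyperk\"ahler manifolds are strongly formal \cite{contro}. Residual finiteness can fail for mapping class groups of simply connected manifolds, as Krannich and Randal-Williams showed \cite{krw}. Mezher \cite{mezher} proved that for $2$-connected manifolds of dimension at least $6$ only exotic spheres can be responsible. Our $M$ is not $2$-connected, and we must deal with the exotic spheres as well. For this we combine profinite approximation as in \cite{genetics,mezher} and surgery on mapping tori as in \cite{kreck-su} with Brown's form of the Kervaire invariant \cite{brown}.

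\section{The formality of a hyperk\"ahler manifold}
Throughout, $M$ is a closed, oriented, simply connected manifold of dimension $4m$ that admits an irreducible hyperk\"ahlerian structure. Differential graded algebras are real, graded commutative and zero in negative degrees. In this section cohomology has real coefficients.

\subsection*{The de Rham algebra with its Pontryagin forms}
Let $R=\RR[p_1,\dots,p_m]$, with $p_i$ of degree $4i$ and with zero differential. By an \emph{$R$-algebra} we mean a differential graded algebra together with a morphism from $R$. We write $\Ho$ for the category obtained from that of $R$-algebras by inverting the quasi-isomorphisms. Given a real vector bundle with connection $\nabla$ on a manifold $Y$, the Pontryagin forms make the de Rham algebra of $Y$ an $R$-algebra $\Acal(Y,\nabla)$. The Pontryagin classes do the same for $H^\pt(Y)$, to which we give the zero differential.

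Let $\nabla_0,\nabla_1$ be connections on $TM$. Choose a connection $\nabla$ on the pull-back of $TM$ to $M\times[0,1]$ which restricts to them at the two ends. The restriction maps $i_0^*,i_1^*$ are quasi-isomorphisms, so that we have in $\Ho$ the isomorphism
\begin{equation}\label{eq:c}
c=i_1^*(i_0^*)^{-1}:\Acal(M,\nabla_0)\to\Acal(M,\nabla_1).
\end{equation}
Connections form an affine space. So we can interpolate over a square and over a triangle, and this shows that $c$ is independent of $\nabla$ and transitive. We use these isomorphisms to regard the $\Acal(M,\nabla_0)$ as a single object $\Acal_M$ of $\Ho$.

A diffeomorphism $f$ of $M$ gives a map $\Acal(M,\nabla_0)\to\Acal(M,f^*\nabla_0)$ and hence an automorphism $f^*$ of $\Acal_M$. This only depends on the isotopy class of $f$, as one sees by taking for $\nabla$ the pull-back of $\nabla_0$ along an isotopy. We write $H(f)$ for the induced map on cohomology.

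A \emph{formality} of $M$ is an isomorphism $\phi:\Acal_M\to H^\pt(M)$ in $\Ho$ that induces the identity on cohomology. Let $\Fs$ be the set of formalities. We shall see shortly that it is nonempty. The group $U$ of automorphisms of $\Acal_M$ that are trivial on cohomology acts on it simply transitively. Isotopy classes of diffeomorphisms act on it by
\[
f\cdot\phi=H(f)^{-1}\circ\phi\circ f^*.
\]
Let $T\subset\pi_0\Diff(M)$ be the \emph{Torelli group}, by which we mean the kernel of the action on $H^\pt(M;\RR)$. It acts on $\Fs$ through the homomorphism $T\to U$, $f\mapsto (f^*)^{-1}$.

\begin{theorem}[Sullivan \cite{sullivan}, Thm.\ 13.3; see also \cite{hain}, \S6]\label{thm:sullivan}
Let $m\ge2$. Then $U$ is the group of real points of a unipotent algebraic group over $\QQ$. The homomorphism $T\to U$ has finite kernel and its image is an arithmetic subgroup. $\square$
\end{theorem}

Sullivan states this in terms of a minimal model $\mathscr M$ of $M$ with chosen Pontryagin cocycles. To translate, note that $R$ is free on closed generators. So the space of derived $R$-algebra endomorphisms of $\mathscr M$ is the homotopy fiber of $\Map(\mathscr M,\mathscr M)\to\Map(R,\mathscr M)$, and the target has fundamental group $\oplus_iH^{4i-1}(M)$. An automorphism of $\Acal_M$ is therefore a homotopy class of pairs $(\sigma,(b_i)_i)$, where $\sigma$ is an automorphism of $\mathscr M$ and $db_i=\sigma p_i-p_i$. These pairs are Sullivan's algebraic diffeomorphisms. For an actual diffeomorphism, the $b_i$ are given by the Chern--Simons forms implicit in \eqref{eq:c}; they measure what he calls the distortion of the Pontryagin classes.

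So for $m\ge 2$ the group $U$ is torsion free and diffeomorphic to a Euclidean space, and the image of $T$ is a cocompact lattice in it. The kernel of $T\to U$ is the set $T_{\rm tor}$ of elements of finite order in $T$. We give $\Fs$ the topology of a $U$-torsor.

\subsection*{The formality of a complex structure}
We recall the argument of \cite{dgms}. Let $X$ be a compact K\"ahler manifold, with harmonic projection $h$ and Green operator $G$, and let $\Zcal(X)$ be the kernel of $d^c$ on real forms. The K\"ahler identities say that $d^c$ anticommutes with $d$ and $d^*$, commutes with $G$, and has the same Laplacian as $d$. Hence $\Zcal(X)$ is a differential subalgebra which contains the harmonic forms and is preserved by $d^*G$. The formula
\begin{equation}\label{eq:hodge}
1-h=d(d^*G)+(d^*G)d
\end{equation}
shows that its inclusion $\iota$ in the de Rham algebra is a quasi-isomorphism.

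Every $\alpha\in\Zcal(X)$ differs from $h\alpha$ by a $d^c$-exact form. So $h_X(\alpha):=[h\alpha]$ defines a morphism of differential algebras $h_X:\Zcal(X)\to H^\pt(X)$, again a quasi-isomorphism. A form that is $d$-closed and $d^c$-exact has no harmonic part and so is $d$-exact. Thus $h_X(\alpha)$ is the class of any $d$-closed form in $\alpha+\operatorname{Im}(d^c)$. It follows that $h_X$ is independent of the K\"ahler metric and commutes with pull-back by holomorphic maps.

Now let $\nabla$ be the Chern connection of a hermitian holomorphic vector bundle on $X$. Its Pontryagin forms are closed and of type $(2i,2i)$, and so lie in $\Zcal(X)$. Then $\iota$ and $h_X$ are maps of $R$-algebras, and we put
\[
\phi(X,\nabla):=h_X\,\iota^{-1}:\Acal(X,\nabla)\to H^\pt(X).
\]
This isomorphism in $\Ho$ is natural for pull-back by holomorphic maps.

\begin{lemma}\label{lemma:complex}
Let $X$ be a k\"ahlerian complex structure on $M$ and $\nabla$ the Chern connection of a hermitian metric on $TX$. Then the formality $\Phi(X):=\phi(X,\nabla)$ does not depend on the metric. For a diffeomorphism $f$ of $M$ we have $\Phi(f_*X)=f\cdot\Phi(X)$.
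\end{lemma}
\begin{proof}
We use the familiar device from the theory of Bott--Chern forms \cite{gs}. Given two metrics with Chern connections $\nabla_0,\nabla_\infty$, let $\pi:X\times\PP^1\to X$ be the projection and choose a metric on $\pi^*TX$ which restricts to them over $0$ and $\infty$. Let $\nabla$ be its Chern connection. The map $H(\pi)$ is one of $R$-algebras, so we can form in $\Ho$
\[
j=\phi(X\times\PP^1,\nabla)^{-1}\circ H(\pi):H^\pt(X)\to\Acal(X\times\PP^1,\nabla).
\]
For $t\in\{0,\infty\}$, naturality gives $\phi(X,\nabla_t)\,i_t^*\,j=H(i_t)H(\pi)=1$, and so $\phi(X,\nabla_t)^{-1}=i_t^*j$. Restriction to an arc from $0$ to $\infty$ shows that $c\,i_0^*=i_\infty^*$. Hence $c$ takes $\phi(X,\nabla_0)^{-1}$ to $\phi(X,\nabla_\infty)^{-1}$. The last assertion is naturality for the biholomorphism $f:X\to f_*X$.
\end{proof}

\subsection*{The formality of an Einstein metric}
A hyperk\"ahler metric $g$ on $M$ is K\"ahler for a $2$-sphere $S_g$ of complex structures. We denote by $X_J$ the complex manifold given by $J\in S_g$.

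\begin{lemma}\label{lemma:twistor}
The formality $\Phi(X_J)$ is the same for all $J\in S_g$.
\end{lemma}
\begin{proof}
The Levi-Civita connection $\nabla$ is the Chern connection of $g$ for every $J$, and the operators $h$ and $d^*G$ only depend on $g$. Put
\[
\Zcal_g:=\textstyle\bigcap_{J\in S_g}\Zcal(X_J).
\]
This is a differential subalgebra. It contains the harmonic forms and the Pontryagin forms of $\nabla$, and it is preserved by $d^*G$, because all this holds for each $\Zcal(X_J)$. By \eqref{eq:hodge}, its inclusion in $\Acal(M,\nabla)$ is a quasi-isomorphism. On $\Zcal_g$ every $h_{X_J}$ is given by $\alpha\mapsto[h\alpha]$. So $\Phi(X_J)$ is represented by the diagram of $R$-algebras
\[
\Acal(M,\nabla)\hookleftarrow\Zcal_g\xrightarrow{\ h\ }H^\pt(M),
\]
in which $J$ does not appear.
\end{proof}

\section{Teichm\"uller spaces and an extended period map}
We follow the conventions of \cite{looijenga}. So $H=H^2(M;\ZZ)$ carries the Beauville--Bogomolov--Fujiki form $q$ of signature $(3,b_2-3)$, and we fix a continuous choice of orientation on the positive $3$-planes of $H_\RR$. These planes make up the manifold $\Gr_3^+(H_\RR)$, and the period domain $\per$ is the space of oriented positive $2$-planes. The group $\Mod(M)$ consists of the isotopy classes of diffeomorphisms that preserve this choice and the orientation of $M$. It contains $T$, and we write $\rho:\Mod(M)\to\Orth(q)$ for its action on $H$.

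Up to isotopy, the hyperk\"ahlerian complex structures compatible with these orientations form the Teichm\"uller space $\teich$, with separated quotient $\teich_s$. The hyperk\"ahler metrics of volume $1$ form $\teich_\HH$, and the pairs $(g,J)$ with $J\in S_g$ form $\teich_\HK$. We need the following facts from \S\S2--4 of \cite{looijenga}.

\begin{enumerate}
\item[(a)] The period map $\Per:\teich\to\per$ is a local isomorphism. The map $\Per_\HH:\teich_\HH\to\Gr_3^+(H_\RR)$ which assigns to $g$ the span $P_g$ of its K\"ahler classes is a local diffeomorphism.
\item[(b)] The map $\teich_\HK\to\teich_\HH$ is the bundle of oriented $2$-planes $\Pi\subset P_g$. The map $\teich_\HK\to\teich$ is a continuous open surjection with connected fibers, and the image of $(g,\Pi)$ has period $\Pi$. The four Teichm\"uller spaces thus have the same set of connected components, which we denote by $\pi_0\teich$.
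\item[(c)] (The Torelli theorem.) The induced map $\Per_s:\teich_s\to\per$ is an isomorphism on every component, and $\Per_\HH$ is injective on every component.
\item[(d)] The group $\Ker(\rho)$ has finitely many orbits in $\pi_0\teich$. For $\Ccal\in\pi_0\teich$ with stabilizer $\Mod(M)_\Ccal$, the group $\rho(\Mod(M)_\Ccal)$ has finite index in $\Orth(q)$. (This rests on a finiteness theorem of Huybrechts \cite{huybrechts}.)
\end{enumerate}

By Lemma \ref{lemma:complex}, $\Phi$ is a $\Mod(M)$-equivariant map $\teich\to\Fs$. By Lemma \ref{lemma:twistor}, its pull-back to $\teich_\HK$ comes from a map $\teich_\HH\to\Fs$. We denote all these maps by $\Phi$.

\begin{proposition}\label{prop:constant}
The map $\Phi$ is constant on connected components. It thus defines a $\Mod(M)$-equivariant map $\pi_0\teich\to\Fs$.
\end{proposition}
\begin{proof}
It suffices to show that $\Phi$ is locally constant on $\teich_\HH$. Use $\Per_\HH$ to identify a neighborhood $V$ of a given point with an open subset of $\Gr_3^+(H_\RR)$. Let $e_1,e_2,e_3$ be a basis of the plane at that point. Choose convex open neighborhoods $O_i$ of $e_i$ in $H_\RR$ so small that every $(v_1,v_2,v_3)\in O_1\times O_2\times O_3$ spans a $3$-plane belonging to $V$. These planes fill a neighborhood of the given point.

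Move one $v_i$ along a segment in $O_i$ while the other two stay fixed, and let $\Pi$ be the oriented plane spanned by those two. We get a path $P_t$ in $V$ and a lift $(P_t,\Pi)$ to $\teich_\HK$. The image of this lift in $\teich$ is a path in $\Per^{-1}(\Pi)$. That fiber is discrete by (a), so the image is a single point and $\Phi(P_t)$ is constant. Any two triples are joined by three such moves.
\end{proof}

We call $(\Per_s,\Phi):\teich_s\to\per\times\Fs$ the \emph{extended period map}.

\section{The Torelli theorem}

\begin{theorem}[A Torelli theorem for the full Teichm\"uller space]\label{thm:main}
Let $m\ge2$.
\begin{enumerate}
\item[(i)] The image of the extended period map is $\per\times\Lambda$, where $\Lambda\subset\Fs$ is a finite union of orbits of a cocompact lattice in $U$.
\item[(ii)] There is an integer $e$ such that over each $\per\times\{\lambda\}$ with $\lambda\in\Lambda$, the extended period map is a trivial covering with at most $e$ sheets. In particular, it is a proper map $\teich_s\to\per\times\Fs$ with finite fibers.
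\item[(iii)] For $\Ccal\in\pi_0\teich$ and $f\in T$, we have $\Phi(f\Ccal)=\Phi(\Ccal)$ if and only if $f$ has finite order.
\end{enumerate}
\end{theorem}

Together with Lemma \ref{lemma:twistor} and Proposition \ref{prop:constant}, this solves Problem 3.4 of \cite{looijenga} for $m\ge2$. The theorem also tells us which diffeomorphisms are, up to taking powers, monodromy transformations.

\begin{corollary}\label{cor:monodromy}
Let $m\ge 2$ and let $X$ represent a point of the component $\Ccal$. Then $\Mod(M)_\Ccal$ is a subgroup of index at most $e$ in
\[
\{f\in\Mod(M)\,:\,\Phi(X)\circ f^*=H(f)\circ\Phi(X)\}.
\]
\end{corollary}
\begin{proof}
This group is the stabilizer of $\Phi(\Ccal)$, and so it permutes the at most $e$ components on which $\Phi$ takes that value.
\end{proof}

\begin{remark}
The theorem implies that $\teich$ has finitely many components precisely when $\Fs$ is a point. By \cite{kreck-su}, $\Fs$ is a point for the Hilbert square of a $K3$ surface and has positive dimension for the Kummer fourfold.
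\end{remark}

The proof needs one more fact, which is due to Verbitsky \cite{verbitsky}. We include the short argument.

\begin{lemma}\label{lemma:index}
The Torelli group $T$ has finite index in $\Ker(\rho)$.
\end{lemma}
\begin{proof}
Choose a hyperk\"ahler metric with complex structures $I,J,K$ and K\"ahler classes $\omega_I,\omega_J,\omega_K$. An element of $\Ker(\rho)$ acts on $H^\pt(M;\RR)$ as a graded algebra automorphism fixing these classes. So it commutes with their Lefschetz operators $L_I,L_J,L_K$. It also commutes with the dual Lefschetz operators, as these are determined by the former and the grading. The commutator of $L_J$ with the dual of $L_K$ is a nonzero multiple of the operator acting as $\sqrt{-1}(a-b)$ on $H^{a,b}(X_I)$ \cite{so5}. Hence $\Ker(\rho)$ preserves the Hodge and Lefschetz decompositions of $X_I$, and therefore the positive definite form given by the Hodge--Riemann relations. Since it preserves a lattice as well, it acts on $H^\pt(M;\RR)$ through a finite group.
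\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $U$ acts freely on $\Fs$, and $T$ acts through $T/T_{\rm tor}\subset U$. As $\Phi(f\Ccal)=f\cdot\Phi(\Ccal)$, this proves (iii).

By (d) and Lemma \ref{lemma:index}, $T$ has finitely many orbits in $\pi_0\teich$, say those of $\Ccal_1,\dots,\Ccal_r$. Then $\Lambda:=\Phi(\pi_0\teich)$ is the union of the orbits of the points $\Phi(\Ccal_i)$ under $T/T_{\rm tor}$. This group is a cocompact lattice by Theorem \ref{thm:sullivan}, and in particular $\Lambda$ is closed and discrete. By (iii), a fiber of $\Phi$ meets the orbit $T\Ccal_i$ in at most one $T_{\rm tor}$-orbit. So each fiber of $\pi_0\teich\to\Lambda$ has at most $e:=r\,|T_{\rm tor}|$ elements. Finally, by (c) and Proposition \ref{prop:constant}, the extended period map takes each component $\Ccal$ of $\teich_s$ isomorphically onto $\per\times\{\Phi(\Ccal)\}$. This proves (i) and (ii).
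\end{proof}

\section{A refinement and a limitation}

\subsection*{The stabilizer of a component}
Recall that a group is \emph{residually finite} if its subgroups of finite index have trivial intersection. The next theorem is purely topological.

\begin{theorem}\label{thm:rf}
Let $M$ be any closed, simply connected spin manifold of dimension $4m\ge8$. Then $\pi_0\Diff^+(M)$ is residually finite.
\end{theorem}

Before proving it, we apply it to our hyperk\"ahlerian $M$, which is spin since $c_1=0$.

\begin{corollary}\label{cor:split}
Let $m\ge2$ and $\Ccal\in\pi_0\teich$. Then $\Mod(M)_\Ccal$ has a subgroup $\Gamma$ of finite index which $\rho$ maps isomorphically onto a subgroup of finite index of $\Orth(q)$. Moreover, $\Mod(M)$ has a subgroup of finite index of the form $N\rtimes\Gamma$, where $N\subset T$ maps isomorphically onto a lattice in $U$. On the union of the $(N\rtimes\Gamma)$-translates of $\Ccal$, the extended period map is injective.
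\end{corollary}
\begin{proof}
By Theorem \ref{thm:rf} there is a normal subgroup $\Delta\subset\Mod(M)$ of finite index which meets the finite group $T_{\rm tor}$ trivially. By Lemma \ref{lemma:index} and the residual finiteness of the automorphism group of $H^\pt(M;\ZZ)/\text{torsion}$, we can also arrange that $N:=\Delta\cap\Ker(\rho)$ lies in $T$. Then $N$ embeds in $U$ as a lattice and acts freely on $\Fs$.

Put $\Gamma:=\Delta\cap\Mod(M)_\Ccal$. The group $\Gamma\cap\Ker(\rho)=\Gamma\cap N$ fixes $\Phi(\Ccal)$ and so is trivial. By (d), $\rho(\Gamma)$ has finite index in $\Orth(q)$. As $N$ has finite index in $\Ker(\rho)$, the group $N\rtimes\Gamma$ has finite index in $\Mod(M)$. The translates of $\Ccal$ are the $f\Ccal$ with $f\in N$, and $\Phi$ takes distinct values on them.
\end{proof}

The plan for Theorem \ref{thm:rf} is as follows. Surgery theory shows that a diffeomorphism is isotopic to the identity if its mapping torus bounds over $M$ with trivial Kervaire invariant. When $M$ is replaced by a finite approximation, this condition defines a subgroup of finite index. We prove that these subgroups have trivial intersection.

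\subsection*{Finite approximations}
Let $B_\infty\to\BSpin$ be a fibration equivalent to the classifying map $M\to\BSpin$ of the stable tangent bundle. Its fiber $F_\infty$ is simply connected with finitely generated homotopy groups. For a prime $p$, apply the $s$th stage of the Bousfield--Kan $\FF_p$-tower fiberwise, and take the fiber product over $\BSpin$ of the results for $p\le s$. This gives a tower
\[
B_\infty\to\cdots\to B_{s+1}\to B_s\to\cdots\to\BSpin .
\]
For $s<\infty$ the fiber $F_s$ of $B_s\to \BSpin$ is simply connected with finite homotopy groups, and
\begin{equation}\label{eq:bk}
\pi_i(F_\infty)\otimes\hat\ZZ\cong\varprojlim\pi_i(F_s),\qquad H_i(F_\infty;\FF_p)\cong\varprojlim H_i(F_s;\FF_p)
\end{equation}
for all $i$ and $p$ (\cite{bk}, I \S\S6, 8; III \S6; VI \S5). Limits are always taken over finite $s$.

For a finite complex $Z$ over $\BSpin$, let $L_s(Z)$ be the space of lifts to $B_s$. Let $\Omega^s_i$ be the bordism group of $i$-manifolds whose stable tangent bundle comes with a lift to $B_s$; we call these \emph{$B_s$-manifolds}. Part (i) of the next lemma is a fiberwise version of Thm.\ 3.2 of \cite{genetics}.

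\begin{lemma}\label{lemma:approx}
\begin{enumerate}
\item[(i)] For $s<\infty$, the space $L_s(Z)$ has finitely many components and finite homotopy groups. The map $\pi_0L_\infty(Z)\to\varprojlim\pi_0L_s(Z)$ is injective. For $i\ge1$ and any base point, $\pi_iL_\infty(Z)$ is polycyclic with profinite completion $\varprojlim\pi_iL_s(Z)$.
\item[(ii)] We have $H^\pt(B_\infty;\FF_2)=\varinjlim H^\pt(B_s;\FF_2)$. For $i\in\{4m+1,4m+2\}$, the groups $\Omega_i^s$ are finite for all $s\le\infty$, and $\Omega^\infty_i\cong\varprojlim\Omega_i^s$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use that profinite completion is exact on polycyclic groups and that $\varprojlim$ is exact on towers of finite groups.

For (i) we use induction on the number of cells. Let $Z$ be obtained from $Z'$ by attaching a $j$-cell. The case $j=0$ is immediate from \eqref{eq:bk}, so let $j\ge 1$. The fibration $L_s(Z)\to L_s(Z')$ is a pull-back of $\Map(D^j,F_s)\to\Map(S^{j-1},F_s)$. Since $F_s$ is simply connected, a base point in $L_s(Z)$ gives an exact sequence of groups
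\[
\cdots\to\pi_{j+1}(F_s)\to\pi_1L_s(Z)\to\pi_1L_s(Z')\xrightarrow{\partial_s}\pi_j(F_s),
\]
and identifies $\Coker(\partial_s)$ with the set of components of $L_s(Z)$ over the given component of $L_s(Z')$. This proves the finiteness and polycyclicity. The five lemma and \eqref{eq:bk} give the assertion about completions, and also show that $\varprojlim\Coker(\partial_s)=\Coker(\partial_\infty)\otimes\hat\ZZ$. A finitely generated abelian group embeds in its completion, so the injectivity on $\pi_0$ passes from $Z'$ to $Z$.

For (ii), the second isomorphism of \eqref{eq:bk} extends to all finite coefficient groups. By the Serre spectral sequence it passes to the homology of the $B_s$, which gives the first assertion. By the Atiyah--Hirzebruch spectral sequence it passes to bordism with coefficients in $\ZZ/l$. The groups $\Omega_i^s$ are finitely generated, so the limit over $l$ gives $\Omega_i^\infty\otimes\hat\ZZ\cong\varprojlim(\Omega_i^s\otimes\hat\ZZ)$. Finally $\Omega_i^s\otimes\QQ=H_i(B_s;\QQ)$, which is $H_i(\BSpin;\QQ)$ for $s<\infty$ and $H_i(M;\QQ)$ for $s=\infty$. Both vanish for the two values of $i$.
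\end{proof}

Let $\Gs$ be the group of orientation preserving diffeomorphisms of $M$ together with a lift to the spin structure. It is a double cover of $\Diff^+(M)$. We model $L_s(M)$ by the space of stable spin bundle maps from $TM$ to the bundle induced on $B_s$, so that $\Gs$ acts on it. It has a tautological base point $\ell$.

Let $G_s$ be the set of pairs $(f,\gamma)$, with $f\in\Gs$ and $\gamma$ a homotopy class of paths in $L_s(M)$ from $\ell$ to $f\ell$. It is a group for the product $(f,\gamma)(f',\gamma')=(ff',\gamma*f\gamma')$. Such a pair determines a $B_s$-structure on the vertical tangent bundle of the mapping torus $M_f\to S^1$. We give $S^1$ the stable framing that extends over the disk, so that $M_f$ becomes a $B_s$-manifold.

Two pairs similarly determine an $M$-bundle $E$ with $B_s$-structure over a pair of pants $S\subset\RR^2$. It is a bordism from $M_f\sqcup M_{f'}$ to $M_{ff'}$. So the mapping torus defines a homomorphism
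\[
\tau_s:G_s\to\Omega^s_{4m+1}.
\]

\subsection*{The Arf invariant of a null-bordism}
Put $k=2m+1$. In this subsection cohomology has coefficients in $\FF_2$. The Wu class $v_{k+1}$ of $M$ vanishes, because $k+1>\frac12\dim M$. By Lemma \ref{lemma:approx} we can choose $s_0<\infty$ such that $v_{k+1}$ already vanishes on $B_{s_0}$ and $H^\pt(B_{s_0})\to H^\pt(M)$ is onto. From now on $s_0\le s\le\infty$, so that every $B_s$-manifold is a $B_{s_0}$-manifold.

Brown (\cite{brown}, \S1) proves that there is then a homomorphism $\beta$ from the reduced bordism group $\tilde\Omega^{s_0}_{2k}(K(\FF_2,k))$ to $\ZZ/4$ with the following property. For every closed $B_{s_0}$-manifold $W$ of dimension $2k$, the function $\psi(x):=\beta[W,x]$ on $H^k(W)$ satisfies
\[
\psi(x+y)=\psi(x)+\psi(y)+2\langle xy,[W]\rangle.
\]
As $k$ is odd and $W$ is oriented, $x^2=Sq^1Sq^{k-1}x=0$. So $\psi$ takes values in $2\ZZ/4$, which we identify with $\FF_2$, and is an ordinary quadratic form. Its Arf invariant $\Arf(W)$ is a bordism invariant, and for framed manifolds $\psi$ is Kervaire's form (\emph{loc.\ cit.}).

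The same formula defines $\psi$ on $H^k(W,\partial W)$ when $W$ has a boundary. It is compatible with extension by zero from submanifolds of codimension $0$, and passing to the double shows that it is still quadratic.

We make one adjustment. For the product $M\times D^2$, the form $\psi$ is linear on $H^k(M\times D^2,M\times S^1)\cong H^{k-2}(M)$, as all products vanish there. So it is given by pairing with a class in $H^k(M)$. Lift this class to $w\in H^k(B_{s_0})$ and replace $\psi(x)$ by $\psi(x)+\langle xw,[W]\rangle$. This preserves all the properties just listed, and now
\begin{equation}\label{eq:normal}
\psi=0\quad\text{on } H^k(M\times D^2,M\times S^1).
\end{equation}

The radical of the intersection form on $H^k(W,\partial W)$ is the image of the coboundary $\delta$ on $H^{k-1}(\partial W)$. We call $W$ \emph{admissible} if $\psi$ vanishes on it. Since the radical is supported in a collar, this only depends on $\partial W$. For admissible $W$, let $\Arf(W)$ be the Arf invariant of the nondegenerate quotient.

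If $W$ and $W'$ are admissible with the same boundary, then
\begin{equation}\label{eq:novikov}
\Arf(W\cup-W')=\Arf(W)+\Arf(W').
\end{equation}
Indeed, $\psi$ vanishes on the image $I$ of $H^{k-1}(\partial W)$ in $H^k(W\cup-W')$, so the left side is the Arf invariant of $I^\perp/I$. The space $I^\perp$ consists of the classes that vanish on $\partial W$. So $H^k(W,\partial W)\oplus H^k(W',\partial W')$ maps onto $I^\perp$, and this map preserves $\psi$.

\begin{lemma}\label{lemma:arf}
Let $W$ and $W'$ be $B_s$-manifolds whose boundaries are the mapping tori of elements $(f,\gamma)$ and $(f',\gamma')$ of $G_s$.
\begin{enumerate}
\item[(i)] $W$ is admissible.
\item[(ii)] The manifold $W''=W\cup W'\cup E$, with boundary $M_{ff'}$, satisfies $\Arf(W'')=\Arf(W)+\Arf(W')$.
\item[(iii)] If $s=\infty$ and $\Arf(W)=0$, then $f$ is isotopic to the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
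Fix a linear lift of $H^\pt(M)$ to $H^\pt(B_s)$. In this way $y\in H^\pt(M)$ gives a class on every $B_s$-manifold, which we also denote by $y$.

(i) By the Leray--Hirsch theorem, every class in $H^{k-1}(M_f)$ has the form $y_1+ty_2$, where $t$ is pulled back from the generator of $H^1(S^1)$. We have $\delta y_1=0$, as $y_1$ extends over $W$. The class $\delta(ty_2)$ is an extension by zero from a copy of $M\times D^2$ in the collar, lying over an arc of $S^1$. So $\psi$ vanishes on it by \eqref{eq:normal}.

(ii) We have $H^\pt(W'',E)=H^\pt(W,\partial W)\oplus H^\pt(W',\partial W')$ and the exact sequence
\[
H^k(W'',E)\to H^k(W'',\partial W'')\to H^k(E,\partial W'')\to H^{k+1}(W'',E).
\]
The first map preserves $\psi$, so it suffices to prove that the last one is injective. The cohomology of $S$ relative to its outer boundary is spanned by a single class $a$ of degree $1$, which is nonzero on both inner circles. By Leray--Hirsch, every element of $H^k(E,\partial W'')$ is $ay$ for some $y\in H^{2m}(M)$. Its image in $H^{k+1}(W,\partial W)$ is $\delta(ty)$. For $y'\in H^{2m}(M)$ we have $\langle\delta(ty)y',[W]\rangle=\langle yy',[M]\rangle$. By Poincar\'e duality on $M$, this image is nonzero when $y\ne0$.

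(iii) The $B_\infty$-structure is a map $W\to M$ covered by a map of stable tangent bundles. Extend $M_f\to S^1$ to a map $W\to D^2$. Together these give a normal map $W\to M\times D^2$ of degree one. On the boundary it is a map over $S^1$ which is an equivalence on a fiber, and hence it is a homotopy equivalence there. So it has a surgery obstruction in $L_{2k}(\ZZ)=\FF_2$ \cite{browder}.

Suppose this obstruction is nonzero. Let $Q$ be the framed plumbing of Kervaire invariant one, whose boundary is a homotopy sphere. The boundary connected sum $W\natural Q$ is admissible and has Arf invariant $1$, while its surgery obstruction is zero. It is then normally bordant, relative to its boundary, to a manifold pair homotopy equivalent to $(M\times D^2,M\times S^1)$. Such a pair has zero intersection form, and hence Arf invariant $0$. This contradicts \eqref{eq:novikov} and bordism invariance.

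So the obstruction vanishes, and we may assume that $W\to M\times D^2$ is a homotopy equivalence. Cut $M_f$ along two fibers into two copies of $M\times[0,1]$. Then $W$ is a relative $h$-cobordism between them. The $h$-cobordism theorem gives a pseudo-isotopy from $f$ to the identity, and Cerf's theorem \cite{cerf} turns it into an isotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rf}]
Let $A_s\subset\FF_2$ be the image of $\Arf:\Omega^s_{2k}\to\FF_2$. By \eqref{eq:novikov} and Lemma \ref{lemma:arf}, the Arf invariant of a null-bordism defines a homomorphism $\Ker(\tau_s)\to\FF_2/A_s$. Let $G_s^0$ be its kernel. It consists of the pairs whose mapping torus bounds a $B_s$-manifold with Arf invariant $0$.

Let $s<\infty$. Then $G_s^0$ has finite index in $G_s$, as $\Omega^s_{4m+1}$ is finite. The image of $G_s$ in $\Gs$ is the stabilizer of an element of the finite set $\pi_0L_s(M)$. So the image $\Delta_s$ of $G_s^0$ in $\pi_0\Diff^+(M)$ has finite index. We show that $\bigcap_s\Delta_s$ is trivial.

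By Lemma \ref{lemma:approx}(ii) we can fix $s<\infty$ such that $\Omega^\infty_{4m+1}\to\Omega^s_{4m+1}$ is injective and such that $\Omega^s_{2k}$ and $\Omega^\infty_{2k}$ have the same image in $\Omega^{s_0}_{2k}$. Then $A_s=A_\infty$, and so $G_\infty^0$ is the preimage of $G_s^0$ in $G_\infty$. By Lemma \ref{lemma:approx}(i) there is a finite $s'\ge s$ such that $\pi_1L_{s'}(M)$ and $\pi_1L_\infty(M)$ have the same image in $\pi_1L_s(M)$.

Now take a diffeomorphism whose class lies in every $\Delta_u$, $u<\infty$. Isotopies do not change the mapping torus, and there are only two lifts to $\Gs$. So one of these lifts, say $f$, is the first component of an element of $G_u^0$ for infinitely many $u$, and hence for all finite $u$. In particular $\ell$ and $f\ell$ lie in the same component of every $L_u(M)$. By Lemma \ref{lemma:approx}(i) they are joined by a path in $L_\infty(M)$.

Choose $(f,\gamma)\in G^0_{s'}$. The path $\gamma$ differs from the one just found by an element of $\pi_1L_{s'}(M)$. By the choice of $s'$, its image in $L_s(M)$ is therefore homotopic to the image of a path $\gamma_\infty$ in $L_\infty(M)$. By the choice of $s$, we have $(f,\gamma_\infty)\in G_\infty^0$. Lemma \ref{lemma:arf}(iii) now shows that $f$ is isotopic to the identity.
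\end{proof}

\subsection*{The finite ambiguity cannot be removed}
We finally show that Theorem \ref{thm:main} does not in general hold with $e=1$.

\begin{proposition}\label{prop:exotic}
Let $X$ be the Hilbert scheme of $m$ points on a $K3$ surface and $M$ its underlying manifold. Suppose that the Euler characteristic of $M$ is odd, as is the case for $m=8$ and for infinitely many other $m$. Then there is a diffeomorphism $f$ of $M$, supported in a disk, such that $X$ and $f_*X$ lie in different components of $\teich$. They have the same image under the extended period map, and $f$ is isotopic to the identity through homeomorphisms.
\end{proposition}
\begin{proof}
By G\"ottsche \cite{gottsche}, the Euler characteristics have the generating series $\prod_{i\ge1}(1-x^i)^{-24}$. By Jacobi's identity this is modulo $2$ the inverse of $\sum_{i\ge0}x^{4i(i+1)}$. The latter series has unbounded gaps, so it is not a rational function over $\FF_2$ and its inverse is not a polynomial. Hence odd values occur for infinitely many $m$. These $m$ are multiples of $8$, and $m=8$ is among them. We write $4m=8j$ and note that the signature of $M$ is odd.

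There is a homotopy sphere $\Sigma$ of dimension $8j+1$ whose $\alpha$-invariant in $KO_{8j+1}=\ZZ/2$ is nonzero (see \cite{hitchin}, \S4). It is defined by a diffeomorphism of the $8j$-disk relative to its boundary. We extend this by the identity to a diffeomorphism $f$ of $M$, so that $M_f\cong(M\times S^1)\#\Sigma$. The class of $f$ lies in $T$ and has finite order, so $X$ and $f_*X$ have the same extended period. The Alexander trick gives the topological isotopy.

Suppose $f$ preserves the component of $X$. It acts trivially on $H$, so by (c) it fixes that component of $\teich_\HH$ pointwise. By (b) it then fixes the point $X$ of $\teich$. So $f$ is isotopic to an automorphism of $X$ that acts trivially on $H$. Such an automorphism is the identity (\cite{beauville}, Prop.\ 10). Hence $(M\times S^1)\#\Sigma$ is diffeomorphic to $M\times S^1$, and we show that this is impossible.

Let $V$ be an integral polynomial in the exterior powers of the reduced tangent bundle $\tilde T$. The $\alpha$-invariant twisted by $V$ is a spin bordism invariant. Give $(M\times S^1)\#\Sigma$ the spin structure for which the first summand bounds. As $\Sigma$ is stably parallelizable, the invariant is then $\rk V$ modulo $2$. On $M\times S^1$ there are two spin structures. For the bounding one the invariant is $0$, and for the other it is the index $\hat A(M;V)$ modulo $2$. Taking $V=1$ rules out the first, and so
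\[
\hat A(M;V)\equiv\rk V\pmod 2\qquad\text{for all } V.
\]

We apply this to the coefficients of $\Theta=\bigotimes_{i\ge1}\Lambda_{-x^{2i-1}}\tilde T\otimes S_{x^{2i}}\tilde T$, in the manner of Ochanine \cite{ochanine}. This series has rank $1$, so $\hat A(M;\Theta)\equiv1\pmod 2$. But $\hat A(M;\Theta)$ is the elliptic genus of $M$, and by \cite{zagier} it has the form
\[
\hat A(M;\Theta)=\sum_{i=0}^j a_i\,(8\delta)^{2j-2i}\varepsilon^i,\qquad 8\delta\in-1+24x\ZZ[[x]],\quad\varepsilon\in x+x^2\ZZ[[x]],
\]
where the substitution $\delta=\varepsilon=1$ on the right gives the signature of $M$. Comparing coefficients of $x^0,\dots,x^j$ in turn shows that the $a_i$ are integers and that $a_1,\dots,a_j$ are even. So the signature $\sum_i 64^{j-i}a_i$ is even, a contradiction.
\end{proof}

\begin{question}
Is there a natural invariant of Einstein metrics that separates the components of $\teich_\HH$ completely? Proposition \ref{prop:exotic} shows that it would have to detect exotic spheres. We have not found one, and we do not know the least possible $e$ in Theorem \ref{thm:main}.
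\end{question}

\begin{thebibliography}{99}
\bibitem{bl} B.~Bakker, C.~Lehn, \emph{The global moduli theory of symplectic varieties}, J. reine angew. Math. 790 (2022), 223--265.
\bibitem{beauville} A.~Beauville, \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, in: Classification of algebraic and analytic manifolds, Progr. Math. 39, Birkh\"auser (1983), 1--26.
\bibitem{bk} A.~K.~Bousfield, D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer (1972).
\bibitem{browder} W.~Browder, \emph{Surgery on simply-connected manifolds}, Springer (1972).
\bibitem{brown} E.~H.~Brown, \emph{Generalizations of the Kervaire invariant}, Ann. of Math. 95 (1972), 368--383.
\bibitem{cerf} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.
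\bibitem{contro} A.~P.~Contr\`o, \emph{Multicomplexes in action: strong formality of compact hyperk\"ahler manifolds}, arXiv:2610.40639.
\bibitem{dgms} P.~Deligne, P.~Griffiths, J.~Morgan, D.~Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975), 245--274.
\bibitem{gk} A.~Gerasimov, A.~Kotov, \emph{Transgression on hyperk\"ahler manifolds and generalized higher torsion forms}, arXiv:math/0012248.
\bibitem{gs} H.~Gillet, C.~Soul\'e, \emph{Characteristic classes for algebraic vector bundles with Hermitian metric, I}, Ann. of Math. 131 (1990), 163--203.
\bibitem{gottsche} L.~G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. 286 (1990), 193--207.
\bibitem{hain} R.~Hain, \emph{Mapping class groups of simply connected K\"ahler manifolds}, arXiv:2304.01410.
\bibitem{hitchin} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974), 1--55.
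\bibitem{huybrechts} D.~Huybrechts, \emph{Finiteness results for compact hyperk\"ahler manifolds}, J. reine angew. Math. 558 (2003), 15--22.
\bibitem{krw} M.~Krannich, O.~Randal-Williams, \emph{Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic}, C. R. Math. 358 (2020), 469--473.
\bibitem{kreck-su} M.~Kreck, Y.~Su, \emph{Finiteness and infiniteness results for Torelli groups of (hyper-)K\"ahler manifolds}, arXiv:1907.05693.
\bibitem{looijenga} E.~Looijenga, \emph{Teichm\"uller spaces and Torelli theorems for hyperk\"ahler manifolds}, Math. Z. 298 (2021), 261--279.
\bibitem{menet} G.~Menet, \emph{Global Torelli theorem for irreducible symplectic orbifolds}, arXiv:1805.12426.
\bibitem{mezher} F.~Mezher, \emph{Residual finiteness of some automorphism groups of high dimensional manifolds}, arXiv:2410.08902.
\bibitem{ochanine} S.~Ochanine, \emph{Elliptic genera, modular forms over $KO_*$ and the Brown--Kervaire invariant}, Math. Z. 206 (1991), 277--291.
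\bibitem{genetics} D.~Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974), 1--79.
\bibitem{sullivan} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977), 269--331.
\bibitem{so5} M.~Verbitsky, \emph{Action of the Lie algebra of $SO(5)$ on the cohomology of a hyperk\"ahler manifold}, Funct. Anal. Appl. 24 (1990), 229--230.
\bibitem{verbitsky} M.~Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013), 2929--2986; erratum, ibid. 169 (2020), 1037--1038.
\bibitem{zagier} D.~Zagier, \emph{Note on the Landweber--Stong elliptic genus}, in: Elliptic curves and modular forms in algebraic topology, Lecture Notes in Math. 1326, Springer (1988), 216--224.
\end{thebibliography}

\end{document}
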